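\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{Definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{Remark}{Remark}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\A}{\mathbb A}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\I}{\mathrm I}
\newcommand{\na}{\nabla}
\newcommand{\ve}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\cov}{cov}
\DeclareMathOperator{\Var}{Var}

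\title[Compressible Active Liquid Crystals]
{Global Weak Solutions for Compressible Active Liquid Crystals with Flow Alignment and Density-Dependent Anisotropic Viscosity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We consider compressible active liquid crystals described by a $Q$-tensor. Global weak solutions with large data and vacuum are constructed on the torus in dimensions $d=2,3$, for every flow-alignment parameter and every adiabatic exponent $\gamma>d/2$. The viscosity tensor is bounded and uniformly elliptic, and it may depend on the density and on $Q$. No smallness of its anisotropy or variation, and no algebraic relation between its coefficients, is assumed. As a special case, we obtain global weak solutions of the compressible Navier-Stokes equations with such viscosities.
\end{abstract}
\maketitle

\section{Introduction}

In a nematic liquid crystal, elongated particles flow while sharing a local orientation. The material is called active if the particles exert stresses of their own. A flow acts on the orientation in two ways: its vorticity rotates the particles, and its rate of strain aligns them. The second effect, flow alignment, is part of the standard models of active nematics, but it is absent from the existence theory for compressible $Q$-tensor flows.

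We study the following system on the torus $\T^d$, $d=2,3$:
\begin{equation}\label{sys}
\begin{cases}
\partial_t\rho+\dv(\rho u)=0,\\
\partial_t(\rho u)+\dv(\rho u\otimes u)+\na\rho^\gamma
=\dv\big(\A(\rho,Q)\na u+\Sigma(\rho,Q)\big)\\
\hspace{35mm}+\dv\big(F\,\I-\na Q\odot\na Q-S^*(Q)H\big),\\
\partial_tQ+u\cdot\na Q-S(Q)\na u=\Gamma H.
\end{cases}
\end{equation}
Here $\rho\ge0$ is the density, $u$ is the velocity, and $Q$ takes values in the space $S_0^d$ of symmetric traceless matrices. We write $(\na u)_{ij}=\partial_ju_i$, $A:B=A_{ij}B_{ij}$, and $(\na Q\odot\na Q)_{ij}=\partial_iQ:\partial_jQ$. The Landau-de Gennes energy density and the molecular field are
\begin{align*}
F&=\tfrac12|\na Q|^2+\tfrac a2|Q|^2-\tfrac b3\tr(Q^3)+\tfrac c4|Q|^4,\\
H&=\Delta Q-aQ+b\big(Q^2-\tfrac1d|Q|^2\I\big)-c|Q|^2Q,
\end{align*}
with constants $c,\Gamma>0$ and $a,b\in\R$. The viscosity $\A$ is a linear map on matrices, and $\Sigma$ is the active stress, for instance $\Sigma=\kappa(\rho)Q$. Finally, $S(Q):\R^{d\times d}\to S_0^d$ is linear, with adjoint $S^*(Q)$.

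Let $G^{\rm a}$ and $G^0$ be the skew part and the symmetric traceless part of a matrix $G$. The active model studied in the incompressible case by Chen-Majumdar-Wang-Zhang \cite{CMWZ1} has
\begin{equation}\label{S1}
S(Q)G=G^{\rm a}Q-QG^{\rm a}+\lambda|Q|G^0,\qquad -S^*(Q)H=QH-HQ-\lambda|Q|H,
\end{equation}
where $\lambda\in\R$ is the alignment parameter. The Beris-Edwards model has, with $\xi\in\R$ and $\tilde Q=Q+\I/d$,
\begin{equation}\label{S2}
S(Q)G=G^{\rm a}Q-QG^{\rm a}+\xi\big(G^0\tilde Q+\tilde QG^0-2(Q:G^0)\tilde Q\big).
\end{equation}

We assume that $\A$ and $\Sigma$ are continuous on $[0,\infty)\times S_0^d$ and locally Lipschitz on $(0,\infty)\times S_0^d$, that $S$ is locally Lipschitz, and that the following hold for some $\mu>0$ and $\ell\in\{1,2\}$:
\begin{enumerate}
\item[(A1)] $|\A|+\rho|\partial_\rho\A|\le C$, and $\A G:G\ge2\mu|G^0|^2$ for all $G$;
\item[(A2)] $|\Sigma|+\rho|\partial_\rho\Sigma|\le C(1+|Q|)$, and $|S(Q)|\le C(1+|Q|)^\ell$;
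\item[(A3)] $\gamma>d/2$, and in addition $\gamma\ge7/4$ if $d=3$ and $\ell=2$.
\end{enumerate}
Thus $\ell=1$ for \eqref{S1} and $\ell=2$ for \eqref{S2}.

For the Navier-Stokes equations with constant isotropic viscosity, global weak solutions were constructed by Lions \cite{Lions}, and Feireisl-Novotn\'y-Petzeltov\'a \cite{FNP} reached $\gamma>3/2$ in three dimensions. Their proofs use the effective viscous flux, a scalar relation between the pressure and $\dv u$ that is lost for anisotropic viscosity. Bresch-Jabin \cite{BJ} treated small anisotropy, independent of $x$ and $\rho$, for larger $\gamma$. Bresch-Burtea \cite{BB1,BB2} treated anisotropic viscosities for the quasi-stationary Stokes system and the stationary equations. For density-dependent viscosities, Vasseur-Yu \cite{VY} and Bresch-Vasseur-Yu \cite{BVY} obtained weak solutions under the Bresch-Desjardins relation between the two coefficients, while Vaigant-Kazhikhov \cite{VK} treated two-dimensional flows with constant shear viscosity. To our knowledge, the full evolution problem with large data has remained open both for general anisotropy and for general density dependence.

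For compressible $Q$-tensor flows, Wang-Xu-Yu \cite{WXY} obtained weak solutions in the passive case, and Chen-Majumdar-Wang-Zhang \cite{CMWZ2} in the active case with a diffusing concentration. Both works assume constant isotropic viscosity and no flow alignment. Then $S^*H$ is skew and does not enter the effective viscous flux. For the incompressible theory, see \cite{PZ,CMWZ1} and the recent papers \cite{YY,ZSX}.

In this paper we prove that \eqref{sys} has global weak solutions under (A1)--(A3) (Theorem \ref{main}). Omitting $Q$ gives weak solutions of the Navier-Stokes equations with anisotropic, density-dependent viscosity (Corollary \ref{NS}). We do not treat degenerate or unbounded viscosities, or the general non-monotone pressure laws of \cite{BJ}.

Our starting point is the idea of \cite{CMWZ1} that the alignment term and its stress cancel at high frequencies, once the coefficient $Q$ is frozen, just as they do in the basic energy law. There it yields higher regularity. We apply it to the oscillations of a sequence of solutions, for which flow alignment then acts as an additional viscosity $\Gamma^{-1}S^*S$. This viscosity is nonnegative, but it is neither isotropic nor small.

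The main difficulty is that the momentum equation cannot be tested with the oscillating part of the velocity, because the pressure and the inertia are not integrable enough. We therefore project the oscillations onto the space of sequences with bounded material derivative. This space contains the bounded functions of the density. It is an algebra, and a Littlewood-Paley commutator estimate shows that it is invariant under singular integrals. Inertia disappears under the projection, and the energy method applies to the elliptic problem that remains. The result is a lower bound for the correlation of $\rho^\gamma$ and $\dv u$, which replaces the effective viscous flux identity.

Several other ingredients are borrowed. The commutator treatment of inertia is due to Lions \cite{Lions}. Our bound on the variance of the pressure is a variant of Feireisl's bound on the oscillation defect measure \cite{Fei}. Using the energy to compare $\overline{\rho^\gamma}$ with $\rho^\gamma$ is the idea of \cite{BB1}, and renormalizing a defect to handle an $L^1$ growth rate follows Lions-Masmoudi \cite{LM}. The locality of singular integrals on oscillations underlies H-measures \cite{Tar}, and \eqref{LS} below is a Lippmann-Schwinger equation, as used for composites \cite{Mil}. Damping of the continuity equation, in place of artificial diffusion, appears in \cite{CMZ}.

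The paper proceeds as follows. In \S2 we derive the energy law and the a priori estimates. In \S3 we state the existence theorem and reduce it to the compactness of the density. In \S4 we prove the high-frequency cancellation, and in \S5 we deduce the compactness. Appendix A contains two auxiliary lemmas.

\section{The Energy Law and A Priori Estimates}

Fix $T>0$ and let $U=(0,T)\times\T^d$. We write $\|\cdot\|_q$ for the norm of $L^q(U)$, $L^qX$ for $L^q(0,T;X)$, and $C_wX$ for the weakly continuous maps from $[0,T]$ to $X$. The material derivative is
\[
Df=\partial_tf+\partial_j(u_jf)-f\dv u .
\]

Replacing $\A G$ by $\A G+\mu((\tr G)\I-G^\top)$ changes neither $\dv(\A\na u)$ nor $\int\A\na u:\na u\,dx$. Since $2|G^0|^2=|G|^2+G^\top:G-\frac2d(\tr G)^2$, we may assume from now on that
\begin{equation}\label{coer}
\A G:G\ge\mu|G|^2 .
\end{equation}
We also note that $\dv(F\I-\na Q\odot\na Q)=-H:\na Q$ for $Q\in H^2$, where $(H:\na Q)_i=H:\partial_iQ$.

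For $\ve,\delta\in[0,1]$, consider the system
\begin{equation}\label{reg}
\begin{cases}
\partial_t\rho+\dv(\rho u)+w\rho=0,\qquad w=\delta\rho^{2\gamma},\\
\partial_t(\rho u)+\dv(\rho u\otimes u)+\cL_\ve u=-\dv\tau+g,\\
DQ=S(Q)\na u+\Gamma H,
\end{cases}
\end{equation}
where $\cL_\ve=1-\Delta+\ve\Delta^4$ and
\[
\tau=\na u-\A\na u-\Sigma+S^*H+\rho^\gamma\I,\qquad g=u-H:\na Q-w\rho u .
\]
For $\ve=\delta=0$ this is \eqref{sys}. The renormalized form of the first equation is
\begin{equation}\label{ren}
D\beta(\rho)=-\rho\beta'(\rho)(\dv u+w)\qquad\text{for all }\beta\in\mathcal B,
\end{equation}
where $\mathcal B$ is the set of $C^1$ functions on $[0,\infty)$ whose derivative has compact support. The energy is
\[
E(t)=\int_{\T^d}\Big(\frac12\rho|u|^2+\frac{\rho^\gamma}{\gamma-1}+F\Big)dx .
\]

\begin{Proposition}\label{energy}
A smooth solution of \eqref{reg} with $\rho>0$ satisfies
\begin{multline}\label{en}
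\frac{dE}{dt}+\int_{\T^d}\Big(\A\na u:\na u+\Gamma|H|^2+\ve|\Delta^2u|^2
+\frac w2\rho|u|^2+\frac{\gamma w}{\gamma-1}\rho^\gamma\Big)dx\\
=-\int_{\T^d}\Sigma:\na u\,dx .
\end{multline}
\end{Proposition}

\begin{proof}
Multiply the three equations by $\frac{\gamma}{\gamma-1}\rho^{\gamma-1}-\frac12|u|^2$, $u$, and $-H$, respectively, and integrate. The pressure terms cancel, as do the two terms containing $H:(u\cdot\na Q)$. The remaining coupling terms cancel because $S^*(Q)H:\na u=H:S(Q)\na u$.
\end{proof}

Let $q_*=10$ if $d=3$, and let $q_*\ge10$ be a large finite number if $d=2$. By (A3), we can arrange that
\begin{equation}\label{holder}
\frac1\gamma\Big(\frac12+\frac\ell{q_*}\Big)+\frac{\ell-1}{q_*}+\frac12\le1 .
\end{equation}

\begin{Proposition}\label{apriori}
Suppose in addition that $E(0)\le E_*$, $\int\rho(0)\,dx\ge m_*>0$, and $\int w(0)\,dx\le1$. There are $\delta_0>0$, $p_0>1$, and $C$, depending only on $E_*,m_*,T$ and the coefficients of \eqref{sys}, such that, for $\delta\le\delta_0$,
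\begin{equation}\label{b1}
\begin{split}
&\|\rho\|_{L^\infty L^\gamma}+\|\sqrt\rho\,u\|_{L^\infty L^2}+\|u\|_{L^2H^1}+\sqrt\ve\|\Delta^2u\|_2\\
&\quad+\|Q\|_{L^\infty H^1\cap L^2H^2}+\|H\|_2+\|w\|_2+\|w(\rho^\gamma+\rho|u|^2)\|_1\le C .
\end{split}
\end{equation}
Moreover, for any distributional solution, \eqref{b1} implies
\begin{gather}
\|\rho u\|_{L^\infty L^{2\gamma/(\gamma+1)}}+\|Q\|_{q_*}
+\|(w\rho,\ \rho u\otimes u,\ \tau-\rho^\gamma\I,\ g,\ DQ,\ \partial_tQ)\|_{p_0}\le C,\label{b2}\\
\|w\rho\|_1\le C(\delta K^{2\gamma+1}+K^{1-\gamma})\qquad\text{for all }K>0.\label{b3}
\end{gather}
\end{Proposition}

\begin{proof}
For large $M$, we have $F+M\ge\frac12|\na Q|^2+|Q|^2+1$. The right side of \eqref{en} is thus at most $\frac\mu2\int|\na u|^2dx+C(E+M|\T^d|)$. Gronwall's inequality bounds the energy and the dissipation. Since $H-\Delta Q$ is bounded in $L^\infty L^2$, $Q$ is bounded in $L^2H^2$. Next,
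\[
\frac d{dt}\int w\,dx+2\gamma\int w^2dx=-(2\gamma-1)\int w\dv u\,dx,
\]
which bounds $\|w\|_2$. Splitting $U$ at $\rho=K$ gives \eqref{b3}. Hence $\int\rho\,dx\ge m_*/2$ for small $\delta$. The mean $u_*$ of $u$ then satisfies
\[
\tfrac12m_*|u_*|\le\|\rho u\|_{L^1}+\|\rho\|_{L^\gamma}\|u-u_*\|_{L^{\gamma/(\gamma-1)}}\le C(1+\|\na u\|_{L^2}),
\]
and \eqref{b1} follows.

For \eqref{b2}, interpolation bounds $Q$ in $L^{q_*}(U)$ and $\na Q$ in $L^{10/3}(U)$. Thus $S\na u$ and $S^*H$ are bounded in $L^{10/7}(U)$, while $u\cdot\na Q$ and $H:\na Q$ are bounded in $L^{5/4}(U)$. Since $\gamma>d/2$, $\rho|u|^2$ is bounded in $L^\infty L^1\cap L^1L^s$ for some $s>1$. Finally,
\[
w\rho=w^{1-1/\gamma}(w\rho^\gamma)^{1/\gamma},\qquad |w\rho u|=(w\rho)^{1/2}(w\rho|u|^2)^{1/2},
\]
and H\"older's inequality completes the proof.
\end{proof}

We next describe the test functions for the momentum equation. For a matrix field $f$, let
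\[
\cK_\ve f=-\cL_\ve^{-1}\dv f,\qquad \Pi_\ve f=\na\cK_\ve f .
\]
These are Fourier multipliers of order $-1$ and $0$, with symbol bounds independent of $\ve$. The symbol of $\Pi_\ve$ is $f\mapsto(fk)\otimes k/(1+|k|^2+\ve|k|^8)$. Therefore $\Pi_\ve$ is self-adjoint on $L^2$, and
\begin{equation}\label{Pi}
0\le\Pi_\ve^2\le\Pi_\ve\le1,\qquad \tr\Pi_0(v\I)=v-(1-\Delta)^{-1}v .
\end{equation}
Call $q\in[4,\infty)$ \emph{large} if $\frac1q+\frac12-\frac1d<\frac{\gamma-1}{2\gamma}$. Such exponents exist because $\gamma>d/2$. With $\frac1r=\frac12+\frac1q$, the embedding $W^{1,r}\subset L^{2\gamma/(\gamma-1)}$ is then compact.

\begin{Lemma}\label{test}
Let $q$ be large. Suppose that $u\in L^2H^1$, $m\in L^\infty L^{2\gamma/(\gamma+1)}$, and $m\otimes u,\tau,g\in L^{q/(q-1)}(U)$ satisfy
\[
\partial_tm+\dv(m\otimes u)+\cL_\ve u=-\dv\tau+g .
\]
Let $f\in L^q(U)$ with $h:=\partial_tf+\partial_j(u_jf)\in L^r(U)$, and set $\psi=\cK_\ve f$. Then
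\begin{equation}\label{psi}
\|\psi\|_{L^qW^{1,q}}+\|D\psi\|_{L^rW^{1,r}}\le C(1+\|u\|_{L^2H^1})\|f\|_q+C\|h\|_r
\end{equation}
uniformly in $\ve$. Moreover, for $\phi\in C_c^\infty(0,T)$,
\begin{equation}\label{id}
\int_U\phi\,(\na u:f-\tau:\Pi_\ve f)=\int_U\big(\phi\,m\cdot D\psi+\phi\,g\cdot\psi+\phi'm\cdot\psi\big).
\end{equation}
\end{Lemma}

\begin{proof}
We have $D\psi=\cK_\ve h+[u_j,\partial_j\cK_\ve]f$, so Lemma \ref{comm} gives \eqref{psi}. By the Sobolev embedding, $\partial_t\psi=D\psi-u\cdot\na\psi$ belongs to $L^1L^{2\gamma/(\gamma-1)}$. We can therefore test the equation with space-time mollifications of $\phi\psi$, use $\cL_\ve\psi=-\dv f$, and remove the mollification.
\end{proof}

\section{Weak Solutions}

The initial data $(\rho,\rho u,Q)|_{t=0}=(\rho_0,m_0,Q_0)$ are assumed to satisfy
\begin{equation}\label{data}
\begin{gathered}
0\le\rho_0\in L^\gamma,\qquad \int\rho_0\,dx>0,\qquad Q_0\in H^1(\T^d;S_0^d),\\
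m_0=\sqrt{\rho_0}\,v_0,\qquad v_0\in L^2,\qquad v_0=0\ \text{ where }\rho_0=0 .
\end{gathered}
\end{equation}
Their energy, with kinetic part $\frac12\int|v_0|^2dx$, is denoted by $E_0$.

\begin{Definition}
A triple $(\rho,u,Q)$ is a finite-energy weak solution of \eqref{sys} on $[0,T]$ if the following hold:
\begin{enumerate}
\item[(i)] $0\le\rho\in C_wL^\gamma$, $u\in L^2H^1$, $\rho u\in C_wL^{2\gamma/(\gamma+1)}$, $Q\in C_wH^1\cap L^2H^2$, and the initial data are attained;
\item[(ii)] system \eqref{sys}, and \eqref{ren} with $w=0$, hold in the sense of distributions;
\item[(iii)] for almost every $t$,
\[
E(t)+\int_0^t\!\!\int_{\T^d}\big(\A\na u:\na u+\Gamma|H|^2\big)\le E_0-\int_0^t\!\!\int_{\T^d}\Sigma:\na u .
\]
\end{enumerate}
\end{Definition}

\begin{Theorem}\label{main}
Let $d=2,3$, and assume {\rm(A1)--(A3)}. For all data \eqref{data} and every $T>0$, system \eqref{sys} has a finite-energy weak solution on $[0,T]$.
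\end{Theorem}

\begin{Corollary}\label{NS}
Let $d=2,3$ and $\gamma>d/2$. Let $\A=\A(\rho)$ satisfy {\rm(A1)}, and let $\pi\in C^1([0,\infty))$ with $|\pi|+\rho|\pi'|$ bounded. For all $(\rho_0,m_0)$ as in \eqref{data} and every $T>0$, the system
\begin{gather*}
\partial_t\rho+\dv(\rho u)=0,\\
\partial_t(\rho u)+\dv(\rho u\otimes u)+\na\big(\rho^\gamma+\pi(\rho)\big)=\dv(\A(\rho)\na u)
\end{gather*}
has a finite-energy weak solution on $[0,T]$.
\end{Corollary}

The corollary follows by taking $\Sigma=-\pi\I$ and deleting $Q$ from the definition and the proof. It covers the operator $\sum_j\mu_j\partial_j^2u$ with arbitrary constants $\mu_j>0$. It also covers the stress $2\mu_1(\rho)(\na u)^0+\mu_2(\rho)(\dv u)\I$ whenever $\inf\mu_1>0$, $\mu_2\ge0$, and the functions $\mu_i$ and $\rho\mu_i'$ are bounded.

The proof of Theorem \ref{main} rests on the following result, which is established in \S4--\S5.

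\begin{Proposition}\label{compact}
Let $(\rho_n,u_n,Q_n)$ solve \eqref{reg}--\eqref{ren} in distributions, with parameters $(\ve_n,\delta_n)$, and satisfy \eqref{b1} uniformly. Assume that $\beta(\rho_n)$ has initial value $\beta(\rho_n(0))$ for $\beta\in\mathcal B$, and that $\rho_n(0)$ converges in $L^1$. Assume also one of the following:
\begin{enumerate}
\item[(I)] $\ve_n\to0$, and $\delta_n=\delta>0$ is fixed;
\item[(II)] $\ve_n=0$, $\delta_n\to\delta=0$, and $\rho_n^\gamma$ is bounded in $L^{p_1}(U)$ for some $p_1>1$.
\end{enumerate}
Then a subsequence of $\rho_n$ converges almost everywhere in $U$.
\end{Proposition}

In case (I), the bound on $\|w_n\|_2$ shows that $\rho_n^\gamma$ is bounded in $L^4(U)$. After decreasing $p_0$, $\tau_n$ is therefore bounded in $L^{p_0}(U)$ in both cases. The time derivatives of $\rho_n$, $\rho_nu_n$, and $Q_n$ are bounded in $L^{p_0}H^{-4}$. By the Arzel\`a-Ascoli theorem and the Aubin-Lions lemma, a subsequence satisfies
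\begin{equation}\label{conv}
\begin{aligned}
&\rho_n\to\rho\ \text{ in }C_wL^\gamma,&&\rho_nu_n\to\rho u\ \text{ in }C_wL^{2\gamma/(\gamma+1)},\\
&u_n\rightharpoonup u\ \text{ in }L^2H^1,&&\rho_nu_n\otimes u_n\rightharpoonup\rho u\otimes u\ \text{ in }L^{p_0}(U),\\
&H_n\rightharpoonup H\ \text{ in }L^2(U),\quad&&Q_n\to Q\ \text{ in }C_wH^1\cap L^2H^1\cap L^8(U).
\end{aligned}
\end{equation}
The products are identified because $L^{2\gamma/(\gamma+1)}$ embeds compactly in $H^{-1}$. In particular, $S(Q_n)\to S(Q)$ in $L^4(U)$, $H$ is the molecular field of $Q$, and the third equation of \eqref{reg} holds in the limit.

\subsection{The Regularized System}

Choose smooth $\rho_{0,\delta}>0$ and $v_{0,\delta}$ that converge to $\rho_0$ in $L^\gamma$ and to $v_0$ in $L^2$, slowly enough that $\delta\int\rho_{0,\delta}^{2\gamma}dx\le1$. Set $u_{0,\delta}=v_{0,\delta}/\sqrt{\rho_{0,\delta}}$. The energies and momenta of the data $(\rho_{0,\delta},u_{0,\delta},Q_0)$ converge to $E_0$ and $m_0$.

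Fix $\ve>0$ and a small $\delta>0$, and let $J_N$ be the projection onto Fourier modes $|k|\le N$. We seek $u$ and $Q$ in the range of $J_N$, with data $J_Nu_{0,\delta}$ and $J_NQ_0$. We replace $H$ by $J_NH$ throughout and apply $J_N$ to the last two equations of \eqref{reg}. The first equation is solved exactly along characteristics:
\begin{equation}\label{char}
D\log\rho=-\dv u-\delta\rho^{2\gamma}.
\end{equation}
The map $v\mapsto J_N(\rho v)$ is invertible on the range of $J_N$ while $\rho$ is positive, and the coefficients are locally Lipschitz. The contraction principle thus gives a local solution, as in \cite{FNP}.

The multipliers $u$ and $J_NH$ are allowed in this scheme, so \eqref{en} and \eqref{b1} hold uniformly in $N$. In particular, $u$ is bounded in $L^2H^4\subset L^2W^{2,\infty}$. By \eqref{char} and its gradient, $\rho$, $1/\rho$, and $\na\rho$ are bounded, and $\partial_t\rho$ is bounded in $L^2L^\infty$. The solution therefore extends to $[0,T]$.

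As $N\to\infty$, a subsequence of the densities converges uniformly, and \eqref{conv} holds for the same reasons as above. The limit solves \eqref{reg}--\eqref{ren} with data $(\rho_{0,\delta},u_{0,\delta},Q_0)$. It satisfies \eqref{b1} and the energy inequality (iii) for these data. Here and below, the inequality follows from weak lower semicontinuity: $\A$ converges boundedly almost everywhere, and $\Sigma$ converges in $L^2(U)$.

\subsection{Convergence as $\ve\to0$}

By case (I) of Proposition \ref{compact}, a subsequence of the densities converges almost everywhere. Hence $\A(\rho_n,Q_n)$, $\Sigma(\rho_n,Q_n)$, and $\rho_n^\gamma$ converge in $L^2(U)$, and $w_n\rho_n$ converges in $L^1(U)$. By Egorov's theorem and the bound in $L^{p_0}(U)$, we also have $w_n\rho_nu_n\rightharpoonup w\rho u$. Finally, $\ve_n\Delta^4u_n\to0$ in $L^2H^{-4}$.

Together with \eqref{conv}, this gives a solution of \eqref{reg}--\eqref{ren} with $\ve=0$. It has the same data, satisfies \eqref{b1} and the energy inequality, and has $\rho\in L^{4\gamma}(U)$.

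\subsection{Convergence as $\delta\to0$}

We first improve the integrability of the pressure. Fix a large $q\ge\max\{\gamma,p_0/(p_0-1)\}$, and let $v=(1+\rho)^{\gamma/q}$. Then $v$ is bounded in $L^\infty L^q$. By Lemma \ref{DL},
\[
|\partial_tv+\dv(uv)|\le Cv(|\dv u|+w),
\]
which is bounded in $L^r(U)$. Apply Lemma \ref{test} with $f=v\I$, and with cutoffs $\phi\uparrow1$ such that $\|\phi'\|_{L^1}\le2$. Since $q>d$, both $\psi$ and $(1-\Delta)^{-1}v$ are bounded in $L^\infty(U)$. By \eqref{b2}, \eqref{Pi}, and \eqref{psi}, every term of \eqref{id} other than $\int\phi\rho^\gamma v$ is bounded. Therefore
\[
\int_U\rho^{\gamma(1+1/q)}\le C\qquad\text{uniformly in }\delta .
\]

Case (II) of Proposition \ref{compact} now gives almost everywhere convergence of the densities along a sequence $\delta_n\to0$, and the pressures converge in $L^1(U)$. By \eqref{b3}, $w_n\rho_n\to0$ in $L^1(U)$, and then $w_n\rho_nu_n\to0$ in $L^1(U)$ by \eqref{b1}. All other terms in \eqref{reg}, \eqref{ren}, and the energy inequality pass to the limit as before. The data are attained by \eqref{conv}. This proves Theorem \ref{main}, given Proposition \ref{compact}.

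\section{The Cancellation at High Frequencies}

Consider a sequence as in Proposition \ref{compact} that satisfies \eqref{conv}. We may assume that $\rho_n$ generates a Young measure $\nu=\nu_{t,x}$ on $[0,\infty)$. Write
\[
\av\beta=\int\beta(s)\,d\nu(s),\qquad \Var\beta=\av{|\beta-\av\beta|^2},\qquad p(s)=s^\gamma,\qquad w(s)=\delta s^{2\gamma}.
\]
Then $\rho=\av s$, and $R:=\av p\ge\rho^\gamma$ is the weak limit of $p_n=\rho_n^\gamma$.

To avoid repeated extractions, we fix a free ultrafilter on $\mathbb N$ and take all limits in $n$ along it. Every bounded sequence $f=(f_n)$ in $L^q(U)$, $1<q<\infty$, then has a weak limit $\bar f$, and every relatively compact sequence converges in norm. Let $D_n$ be the material derivative along $u_n$, and write $\Pi f=(\Pi_{\ve_n}f_n)$.

\subsection{Transported Sequences}

\begin{Definition}
Let $\cT_0$ be the set of sequences $f$ such that $f_n$ is bounded in $L^q(U)$ for every $q<\infty$ and $D_nf_n$ is bounded in $L^r(U)$ for every $r<2$.

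Let $\cT$ be the set of sequences $f$, bounded in $L^q(U)$ for every $q<\infty$, such that
\[
\inf_{f'\in\cT_0}\lim_n\|f_n-f_n'\|_q=0\qquad\text{for every }q<\infty .
\]
Finally, let $\cT^\circ=\{f\in\cT:\bar f=0\}$ and $f^\circ=(f_n-\bar f)$. Matrix-valued sequences are treated componentwise.
\end{Definition}

In the definition of $\cT_0$, one may equivalently replace $D_nf_n$ by $h_n=\partial_tf_n+\dv(u_nf_n)$.

\begin{Lemma}\label{algebra}
\begin{enumerate}
\item[(i)] $\cT$ is an algebra. It contains every constant sequence in $\bigcap_{q<\infty}L^q(U)$, and $(\varphi(\rho_n,Q_n))$ for every bounded continuous $\varphi$.
\item[(ii)] If $f\in\cT$, then $f_n\to\bar f$ in $L^2H^{-1}$.
\item[(iii)] $\Pi$ maps $\cT^\circ$ into itself.
\item[(iv)] If $f\in\cT^\circ$ and $\chi\in L^\infty(U)$, then $\|[\chi,\Pi_{\ve_n}]f_n\|_q\to0$ for every $q<\infty$.
\end{enumerate}
\end{Lemma}

\begin{proof}
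(i) By the product rule in Lemma \ref{DL}, $\cT_0$ is an algebra. By H\"older's inequality, so is $\cT$. Smooth constant sequences lie in $\cT_0$, and the other constant sequences are obtained by density. By \eqref{ren} and \eqref{b1}, $(\beta(\rho_n))\in\cT_0$ for $\beta\in\mathcal B$.

Using partitions of unity, we can approximate $\varphi$ uniformly on $\{s+|Q|\le K\}$ by finite sums $\sum\beta_i(s)\chi_i(Q)$ that are bounded everywhere by $\sup|\varphi|$, with $\beta_i\in\mathcal B$ and $\chi_i\in C_c$. The set $\{\rho_n+|Q_n|>K\}$ has measure at most $C/K$, and $\chi_i(Q_n)\to\chi_i(Q)$ in every $L^q(U)$. This proves the last assertion.

(ii) For $f\in\cT_0$, $\partial_tf_n$ is bounded in $L^{3/2}W^{-1,3/2}$, so the Aubin-Lions lemma applies. The general case follows by approximation.

(iii) For $f\in\cT_0$, we have
\[
\partial_t\Pi_{\ve_n}f_n+\partial_j(u_{n,j}\Pi_{\ve_n}f_n)=\Pi_{\ve_n}h_n+\partial_j[u_{n,j},\Pi_{\ve_n}]f_n .
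\]
By Lemma \ref{comm}, the right side is bounded in $L^r(U)$ for every $r<2$. Thus $\Pi$ preserves $\cT_0$, and hence $\cT$. By (ii), it preserves $\cT^\circ$.

(iv) The values of the symbol of $\Pi_\ve$ at $k,k'\in\mathbb Z^d$ differ by at most $C|k-k'|/(1+|k'|)$. For smooth $\chi$, the commutator is therefore uniformly bounded from $L^2H^{-1}$ to $L^2(U)$, and (ii) gives the claim for $q=2$. Approximate a general $\chi$ in $L^4(U)$, and interpolate to obtain $q>2$.
\end{proof}

The next lemma says that the material derivatives in \eqref{reg} do not correlate with transported oscillations.

\begin{Lemma}\label{inertia}
For every matrix-valued $f\in\cT^\circ$,
\begin{gather}
\lim_n\int_U\big(\na u_n:f_n-\tau_n:\Pi_{\ve_n}f_n\big)=0,\label{i1}\\
\lim_n\int_U\big(S(Q_n)\na u_n+\Gamma H_n\big):f_n=0.\label{i2}
\end{gather}
\end{Lemma}

\begin{proof}
First let $f\in\cT_0$ vanish outside a fixed compact subinterval of $(0,T)$, without assuming $\bar f=0$. Fix a large $q\ge p_0/(p_0-1)$, with its exponent $r$. By Lemma \ref{algebra}(ii), $u_nf_n\rightharpoonup u\bar f$, so that
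\[
h_n\rightharpoonup\bar h=\partial_t\bar f+\dv(u\bar f)\qquad\text{in }L^r(U).
\]
For the same reason, $\psi_n=\cK_{\ve_n}f_n$ converges to $\psi=\cK_0\bar f$ in $L^2(U)$, and hence in $L^q(U)$. It follows that $D_n\psi_n\to D\psi$ in distributions. By \eqref{psi}, this convergence holds weakly in $L^rW^{1,r}$.

On the other hand, \eqref{conv} and the compact embedding $W^{1,r}\subset L^{2\gamma/(\gamma-1)}$ show that $\rho_nu_n\to\rho u$ strongly in $C([0,T];(W^{1,r})^*)$. By \eqref{id}, the left side of \eqref{i1} thus equals
\[
\int_U(\rho u\cdot D\psi+\bar g\cdot\psi).
\]
The weak limit of the momentum equation is
\[
\partial_t(\rho u)+\dv(\rho u\otimes u)+\cL_0u=-\dv\bar\tau+\bar g .
\]
Applying Lemma \ref{test} to this equation and to $\bar f$, we obtain
\begin{equation}\label{i3}
\lim_n\int_U\big(\na u_n:f_n-\tau_n:\Pi_{\ve_n}f_n\big)=\int_U\big(\na u:\bar f-\bar\tau:\Pi_0\bar f\big).
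\end{equation}

Similarly, the strong convergence of $Q_n$ gives
\begin{equation}\label{i4}
\lim_n\int_UD_nQ_n:f_n=-\lim_n\int_UQ_n:h_n=-\int_UQ:\bar h=\int_UDQ:\bar f .
\end{equation}
The integrations by parts are justified by mollifying $Q_n$ and $Q$, using \eqref{b2} and the bound on their gradients in $L^{10/3}(U)$.

Both sides of \eqref{i3} and of \eqref{i4} are continuous for the seminorm $\lim_n\|f_n\|_q$. We may therefore remove the restriction on the support and extend both identities to $\cT$. For $\bar f=0$ they become \eqref{i1}--\eqref{i2}.
\end{proof}

\subsection{The Energy Inequality for the Oscillations}

Let $\cV$ be the Hilbert space obtained from $\cT^\circ$, with the form
\[
(X,Y)=\lim_n\int_UX_n:Y_n,
\]
by factoring out null sequences and completing. Its norm is $\|\cdot\|$. Multiplication by $\chi\in L^\infty(U)$ and the operator $\Pi$ extend to bounded self-adjoint operators on $\cV$. They commute by Lemma \ref{algebra}(iv), and $0\le\Pi^2\le\Pi\le1$.

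For $X,Y\in\cT^\circ$, let $\cov(X,Y)$ be the weak limit of $X_n:Y_n$. Since $\|\cov(X,Y)\|_1\le\|X\|\|Y\|$, this extends to a bilinear map $\cV\times\cV\to L^1(U)$. With $|X|:=\cov(X,X)^{1/2}\in L^2(U)$, we have
\[
(\chi X,Y)=\int_U\chi\cov(X,Y),\qquad |\cov(X,Y)|\le|X||Y|\quad\text{a.e.}
\]
For a bounded continuous $\beta$, we abbreviate $(\beta(\rho_n))^\circ$ to $\beta^\circ$. Then $|\beta^\circ|^2=\Var\beta$.

If $v_n$ is any bounded sequence in $L^2(U)$, the Riesz theorem defines its \emph{projection} $v^\flat\in\cV$ by
\[
(v^\flat,f)=\lim_n\int_Uv_n:f_n\qquad\text{for all }f\in\cT^\circ .
\]
For every indicator function $\chi$, we have
\begin{equation}\label{proj}
\|\chi v^\flat\|\le\lim_n\|\chi v_n\|_2 .
\end{equation}
Set $G=(\na u_n)^\flat$ and $H^\flat=(H_n)^\flat$. By definition,
\begin{equation}\label{corr}
\beta(\rho_n)\dv u_n\rightharpoonup\av\beta\dv u+\cov(\beta^\circ,\tr G).
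\end{equation}

\begin{Proposition}\label{flux}
There are $J\in L^2(U)$ and a measurable function $\cC$ with the following properties.
\begin{enumerate}
\item[(i)] $(\Var p)^{1/2}\le(1+|Q|)^\ell J$ almost everywhere.
\item[(ii)] Let $\vartheta\in\R$. Let $\zeta_k$ be bounded functions with a common Lipschitz constant, such that $\zeta_k(y)=\vartheta y$ for $0\le y\le k$. Then, almost everywhere,
\[
\cov(\zeta_k(p)^\circ,\tr G)\to\vartheta\cC,\qquad
|\cov(\zeta_k(p)^\circ,\tr G)|\le C(1+|Q|)^\ell J^2 .
\]
\item[(iii)] Almost everywhere on $\{\rho>0\}$,
\begin{equation}\label{key}
\cC\ge-C(1+|\na u|+|Q|)^2\Big(\frac R{\rho^\gamma}-1\Big).
\end{equation}
\end{enumerate}
\end{Proposition}

\begin{proof}
Throughout, $\chi$ is the indicator of an arbitrary measurable set on which $Q$ is bounded.

\smallskip
\emph{Step 1: The viscous and active stresses.}
Write $\A_n=\A(\rho_n,Q_n)$ and $\Sigma_n=\Sigma(\rho_n,Q_n)$. Since $\cT$ is an algebra, $\hat\A X=(\A_nX_n)^\circ$ defines an operator on $\cT^\circ$. It extends boundedly to $\cV$, its adjoint is $X\mapsto(\A_n^*X_n)^\circ$, and \eqref{coer} gives
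\begin{equation}\label{coer2}
\cov(\hat\A X,X)\ge\mu|X|^2 .
\end{equation}
For $f\in\cT^\circ$, split $\A_n^*f_n$ into its weak limit and its oscillation. This yields
\[
\lim_n\int_U\A_n\na u_n:f_n=(\hat\A G,f)+\lim_n\int_U(\A_n-\bar\A)\na u:f_n .
\]
Consequently,
\[
(\A_n\na u_n+\Sigma_n)^\flat=\hat\A G+Y,\qquad
Y:=\big((\A_n-\bar\A)\na u+\Sigma_n-\bar\Sigma\big)^\flat .
\]
Since $Q_n$ converges strongly and $|\Sigma_n|^2$ is equi-integrable, \eqref{proj} gives
\[
|Y|^2\le2|\na u|^2\Var\A(\cdot,Q)+2\Var\Sigma(\cdot,Q).
\]
If $|\varphi(s)|+s|\varphi'(s)|\le1$ and $\rho>0$, then, with $y=s/\rho$,
\[
|\varphi(s)-\varphi(\rho)|^2\le C\min\{1,|y-1|^2\}\le C\big(y^\gamma-1-\gamma(y-1)\big).
\]
Integration against $\nu$ shows that $\Var\varphi\le C(R/\rho^\gamma-1)$. By (A1)--(A2), we conclude that
\begin{equation}\label{Y}
|Y|^2\le C(1+|\na u|+|Q|)^2\Big(\frac R{\rho^\gamma}-1\Big)\qquad\text{on }\{\rho>0\}.
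\end{equation}

\emph{Step 2: The cancellation.}
Since $S(Q_n)\to S(Q)$ in $L^4(U)$, we may freeze this coefficient in all the limits. Identity \eqref{i2}, applied to $\chi f$, gives $\chi S(Q)G=-\Gamma\chi H^\flat$. Therefore
\begin{equation}\label{cancel}
(\chi S^*(Q)H^\flat,G)=(H^\flat,\chi S(Q)G)=-\Gamma\|\chi H^\flat\|^2 .
\end{equation}
Moreover, for $f\in\cT^\circ$,
\begin{equation}\label{Theta}
\begin{gathered}
\lim_n\int_U\chi(\tau_n-p_n\I):f_n=(\Theta,f),\\
\Theta:=\chi(G-\hat\A G-Y)+\chi S^*(Q)H^\flat .
\end{gathered}
\end{equation}

\emph{Step 3: The variance of the pressure.}
Let $T_1$ be smooth, concave, and nondecreasing, with $T_1(y)=y$ on $[0,1]$ and $T_1$ constant on $[3,\infty)$. Set $T_k(y)=kT_1(y/k)$ and $P_k=T_k(p)^\circ$.

In case (I), $\Var p\le\av{p^2}\in L^1(U)$, and (i) is immediate. In case (II), apply \eqref{i1} to $f=\chi P_k\I$. By \eqref{Pi}, Lemma \ref{algebra}(ii), and interpolation, $\tr\Pi f-\chi P_k$ tends to zero in every $L^q(U)$. Using Lemma \ref{algebra}(iv) and \eqref{Theta} for the other terms, we find
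\[
\int_U\chi\big(\av{pT_k(p)}-\av p\av{T_k(p)}\big)=(\chi G-\Pi\Theta,\chi P_k\I).
\]
The functions $T_k(y)$ and $y-T_k(y)$ are nondecreasing, so their covariance is nonnegative. The left side is thus at least $\|\chi P_k\|^2$. Hence
\[
\int_U\chi\Var T_k(p)\le d\,(\|\chi G\|+\|\Theta\|)^2\le C\int_U\chi(1+|Q|)^{2\ell}J_0^2,
\]
where $J_0=|G|+|\hat\A G|+|Y|+|H^\flat|\in L^2(U)$. As $\chi$ is arbitrary, the inequality holds pointwise. Fatou's lemma gives (i). In both cases, we enlarge $J$ so that $|G|\le J$.

Now let $\zeta_k$ be as in (ii). Then $\Var\zeta_k(p)\le C\Var p$, which gives the bound in (ii). Since $\av{p^2}<\infty$ almost everywhere,
\begin{equation}\label{cauchy}
\Var\big(\zeta_k(p)-\vartheta T_l(p)\big)\le C\av{p^21_{p>\min\{k,l\}}}\to0\qquad\text{a.e. as }k,l\to\infty .
\end{equation}
Taking $\zeta_k=T_k$ shows that $\cC:=\lim_k\cov(P_k,\tr G)$ exists almost everywhere. The general case of \eqref{cauchy} proves (ii).

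\smallskip
\emph{Step 4: The energy inequality.}
By (i), \eqref{cauchy}, and dominated convergence, $\chi P_k$ converges in $\cV$ to some $P=\chi P$. For $1<s<p_0$, we have $\sup_n\|p_n-T_k(p_n)\|_s\to0$. Thus
\[
\lim_n\int_U\chi p_nf_n=(P,f)\quad\text{for scalar }f\in\cT^\circ,\qquad (P,\tr G)=\int_U\chi\cC .
\]
Apply \eqref{i1} to $\chi f$, and use Lemma \ref{algebra}(iii)--(iv) and \eqref{Theta}. Since $f\in\cT^\circ$ is arbitrary, we obtain the following equation in $\cV$:
\begin{equation}\label{LS}
\chi G=\Pi(\Theta+P\I).
\end{equation}
From $\Pi^2\le\Pi$ it follows that $\|\chi G\|^2\le(\chi G,\Theta+P\I)$. Insert the definition of $\Theta$, and use \eqref{coer2} and the cancellation \eqref{cancel}:
\[
\int_U\chi\cC\ge\int_U\chi\big(\mu|G|^2+\Gamma|H^\flat|^2-|Y||G|\big)\ge-\frac1{4\mu}\int_U\chi|Y|^2 .
\]
Since $\chi$ is arbitrary, \eqref{Y} gives \eqref{key}.
\end{proof}

\begin{Remark}
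The classical argument tests the momentum equation only with singular integrals of functions of the density. The span of these sequences need not be invariant under multiplication by $\A_n$. Passing to the algebra $\cT$ is what makes the projected equation \eqref{LS} closed.
\end{Remark}

\section{Strong Convergence of the Density}

We now show that, by \eqref{key}, the flow cannot create oscillations of the density.

\begin{proof}[Proof of Proposition \ref{compact}]
\emph{Step 1: A chain rule for $(R,\rho,Q)$.}
Let $\beta\in\mathcal B$. Passing to the limit in \eqref{ren}, by Lemma \ref{algebra}(ii) and \eqref{corr}, gives
\begin{equation}\label{mom}
D\av\beta=-\av{s\beta'}\dv u-\av{s\beta'w}-\cov\big((s\beta'-\beta)^\circ,\tr G\big).
\end{equation}
The function $\av\beta$ is weakly continuous in time. Its initial value is $\beta(\rho(0))$, because the initial densities converge strongly.

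Use \eqref{mom} for $R_k=\av{T_k(p)}$ and $\rho^{(k)}=\av{T_k(s)}$. In both cases $s\beta'-\beta$ has the form $\zeta_k(p)$ of Proposition \ref{flux}(ii), with $\vartheta=\gamma-1$ and $\vartheta=0$, respectively. Let $\Phi\in C_c^1(\R^2\times S_0^d)$, apply Lemma \ref{DL} to $\Phi(R_k,\rho^{(k)},Q)$, and let $k\to\infty$.

Dominated convergence applies. Indeed, $R_k$, $\rho^{(k)}$, and $Q$ are bounded on the support of $\Phi$. The terms containing $\dv u$ are then controlled because $0\le yT_k'(y)\le T_k(y)$. The damping terms are controlled by $\av{(s+p)w}\in L^1(U)$, and the covariances by Proposition \ref{flux}(ii). For almost every $t$, we obtain
\begin{multline}\label{chain}
\int_{\T^d}\Phi(R,\rho,Q)(t)\,dx-\int_{\T^d}\Phi\big(\rho(0)^\gamma,\rho(0),Q(0)\big)dx\\
=\int_0^t\!\!\int_{\T^d}\big(\Phi\dv u+\Phi_R\dot R+\Phi_\rho\dot\rho+\Phi_Q:DQ\big),
\end{multline}
where $\dot R$ and $\dot\rho$ denote the measurable functions
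\[
\dot R=-\gamma R\dv u-\gamma\av{pw}-(\gamma-1)\cC,\qquad
\dot\rho=-\rho\dv u-\av{sw}.
\]

\emph{Step 2: The relative defect.}
On $\{\rho>0\}$, let $z=R/\rho^\gamma-1\ge0$ and $\dot z=z_R\dot R+z_\rho\dot\rho$. The terms containing $\dv u$ cancel:
\[
\dot z=-\frac{\gamma-1}{\rho^\gamma}\cC-\frac\gamma{\rho^{\gamma+1}}\big(\av s\av{pw}-\av p\av{sw}\big).
\]
The last bracket is nonnegative, since the nondecreasing functions $s^{\gamma-1}$ and $w(s)$ have nonnegative covariance under the probability measure $s\,d\nu/\rho$. By \eqref{key},
\begin{equation}\label{z}
\dot z\le\rho^{-\gamma}Bz,\qquad B:=C(1+|\na u|+|Q|)^2\in L^1(U).
\end{equation}

Fix $\sigma,\eta\in(0,1)$. Choose $\omega\in C^1([0,\infty))$ with $0\le\omega'\le1$, $\omega=0$ on $[0,\sigma]$, and $\omega'=1$ on $[2\sigma,\infty)$. Then $(s-2\sigma)_+\le\omega(s)\le s$ and $|\omega-s\omega'|\le2\sigma$. Set
\[
\theta(z)=\frac z{z+\eta},\qquad \Psi(R,\rho)=\omega(\rho)\theta(z),
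\]
with $\Psi=0$ for $\rho=0$. From \eqref{z} and $\av{sw}\ge0$, we obtain
\begin{equation}\label{Psi}
\Psi\dv u+\Psi_R\dot R+\Psi_\rho\dot\rho\le2\sigma|\dv u|+\sigma^{1-\gamma}B\,z\theta'(z).
\end{equation}

Although $\rho$ need not be square integrable, $\Psi$ is. Indeed,
\[
\eta\Psi\le\rho\Big(1-\frac{\rho^\gamma}R\Big)\le\gamma(R^{1/\gamma}-\rho)
\le\gamma\av{|R-p|^{1/\gamma}}\le\gamma(\Var p)^{1/(2\gamma)} .
\]
By Proposition \ref{flux}(i) and \eqref{holder}, it follows that
\begin{equation}\label{int}
\Psi\,(1+|Q|)^{\ell-1}(|\na u|+|H|)\in L^1(U).
\end{equation}

\emph{Step 3: Removal of the cutoffs.}
Let $\phi$ be smooth, with $0\le\phi\le1$, $\phi=1$ on $[0,1]$, and $\phi=0$ on $[2,\infty)$. For $K,L\ge1$, take
\[
\Phi=\Psi(R,\rho)\,\phi(R/L)\,\phi(|Q|/K).
\]
On the region $\{\rho\ge0,\ \rho^\gamma\le R\}$, this is the restriction of a $C^1_c$ function. Thus \eqref{chain} applies, and the initial term vanishes.

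The term in which $\phi(R/L)$ is differentiated is supported in $\{R\ge L\}$, where $\Psi\le\rho\le R$. It is bounded by
\[
C1_{\{R\ge L\}}\big(\Psi|\dv u|+\av{pw}+|\cC|1_{\{|Q|\le2K\}}\big),
\]
so its integral tends to zero as $L\to\infty$ with $K$ fixed. The term in which $\phi(|Q|/K)$ is differentiated is bounded by
\[
C1_{\{|Q|\ge K\}}\Psi\,(1+|Q|)^{\ell-1}(|\na u|+|H|),
\]
and its integral tends to zero as $K\to\infty$ by \eqref{int}. Hence \eqref{Psi} yields, for almost every $t$,
\[
\int_{\T^d}\omega(\rho)\theta(z)(t)\,dx\le2\sigma\|\dv u\|_1+\sigma^{1-\gamma}\int_{\{\rho>0\}}B\,\frac{\eta z}{(z+\eta)^2}.
\]
As $\eta\to0$, the last integral vanishes by dominated convergence, and $\theta(z)\uparrow1_{\{z>0\}}$. Letting then $\sigma\to0$, we find that $z=0$ almost everywhere on $\{\rho>0\}$.

By strict convexity of $s^\gamma$, $\nu$ is a Dirac mass on that set. On $\{\rho=0\}$ it is the Dirac mass at zero. Therefore $\rho_n\to\rho$ in measure, and a subsequence converges almost everywhere.
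\end{proof}

This completes the proofs of Theorem \ref{main} and Corollary \ref{NS}.

\appendix
\section{Auxiliary Lemmas}

The first lemma is a form of the commutator estimate of Calder\'on and Coifman-Meyer \cite{CM}. We include a proof because we need uniformity with respect to the symbol.

\begin{Lemma}\label{comm}
Let $M$ be a Fourier multiplier on $\T^d$ whose symbol satisfies $|\partial^\alpha m(k)|\le C_\alpha(1+|k|)^{-|\alpha|}$ on $\R^d$. Let $2<q<\infty$ and $\frac1r=\frac12+\frac1q$. Then
\[
\|[v,M]f\|_{W^{1,r}}\le C\|v\|_{H^1}\|f\|_{L^q},
\]
where $C$ depends only on $d$, $q$, and finitely many $C_\alpha$.
\end{Lemma}

\begin{proof}
Let $\Delta_j$ and $S_j$ be the inhomogeneous dyadic blocks and low-frequency cutoffs \cite{BCD}, and let $\cM$ be the maximal operator. If $a_j$ has spectrum in a ball of radius $C2^j$ about zero, then $|\Delta_i\sum a_j|\le C\sum_{j\ge i-C}\cM a_j$. The Littlewood-Paley and Fefferman-Stein inequalities therefore give
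\begin{equation}\label{LP}
\Big\|\sum_ja_j\Big\|_{W^{1,r}}\le C\Big\|\Big(\sum_j4^j|a_j|^2\Big)^{1/2}\Big\|_{L^r}.
\end{equation}

Use Bony's decomposition $vf=\sum S_{j-1}v\,\Delta_jf+\sum S_{j+2}f\,\Delta_jv$, and the same decomposition for $vMf$. Since $|S_{j+2}f|\le C\cM f$, \eqref{LP} bounds the second sum in $W^{1,r}$ by $C\|v\|_{H^1}\|f\|_{L^q}$. As $M$ is bounded on $L^q$ and $W^{1,r}$, it remains to estimate the sum of the terms $a_j=[S_{j-1}v,M]\Delta_jf$.

In $a_j$, we may localize the symbol to an annulus of size $2^j$. The resulting kernel is bounded by $C_N2^{jd}(1+2^j|y|)^{-N}$. Moreover,
\[
|S_{j-1}v(x)-S_{j-1}v(x-y)|\le C|y|(1+2^j|y|)^d\,\cM(\na v)(x).
\]
Hence $2^j|a_j|\le C\cM(\na v)\,\cM(\Delta_jf)$. We conclude by \eqref{LP}, H\"older's inequality, and the Fefferman-Stein inequality.
\end{proof}

The second lemma is the renormalization theorem of DiPerna-Lions \cite{DL}.

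\begin{Lemma}\label{DL}
Let $u\in L^2H^1$, and let $v\in L^2(U;\R^N)\cap C_wL^1$ with $Dv\in L^1(U)$. If $\Phi\in C^1(\R^N)$ has bounded gradient, then $D\Phi(v)=\na\Phi(v)\cdot Dv$, and $\Phi(v)$ has initial value $\Phi(v(0))$. In particular,
\[
\int_{\T^d}\Phi(v(t))\,dx-\int_{\T^d}\Phi(v(0))\,dx=\int_0^t\!\!\int_{\T^d}\big(\Phi(v)\dv u+\na\Phi(v)\cdot Dv\big).
\]
Moreover, $D(v_1v_2)=v_1Dv_2+v_2Dv_1$ whenever $v_i\in\bigcap_{q<\infty}L^q(U)$ and $Dv_i\in L^{3/2}(U)$.
\end{Lemma}

\begin{thebibliography}{99}

\bibitem{BCD} H. Bahouri, J.-Y. Chemin, and R. Danchin, \emph{Fourier Analysis and Nonlinear Partial Differential Equations}, Springer, 2011.

\bibitem{BB1} D. Bresch and C. Burtea, Global existence of weak solutions for the anisotropic compressible Stokes system, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 37 (2020), 1271--1297.

\bibitem{BB2} D. Bresch and C. Burtea, Weak solutions for the stationary anisotropic and nonlocal compressible Navier-Stokes system, \emph{J. Math. Pures Appl.} 146 (2021), 183--217.

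\bibitem{BJ} D. Bresch and P.-E. Jabin, Global existence of weak solutions for compressible Navier-Stokes equations: thermodynamically unstable pressure and anisotropic viscous stress tensor, \emph{Ann. of Math.} 188 (2018), 577--684.

\bibitem{BVY} D. Bresch, A. Vasseur, and C. Yu, Global existence of entropy-weak solutions to the compressible Navier-Stokes equations with non-linear density dependent viscosities, \emph{J. Eur. Math. Soc.} 24 (2022), 1791--1837.

\bibitem{CMZ} N. Chaudhuri, P. B. Mucha, and E. Zatorska, A new construction of weak solutions to compressible Navier-Stokes equations, \emph{Math. Ann.} (2024).

\bibitem{CMWZ1} G.-Q. Chen, A. Majumdar, D. Wang, and R. Zhang, Global existence and regularity of solutions for active liquid crystals, \emph{J. Differential Equations} 263 (2017), 202--239.

\bibitem{CMWZ2} G.-Q. Chen, A. Majumdar, D. Wang, and R. Zhang, Global weak solutions for the compressible active liquid crystal system, \emph{SIAM J. Math. Anal.} 50 (2018), 3632--3675.

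\bibitem{CM} R. Coifman and Y. Meyer, On commutators of singular integrals and bilinear singular integrals, \emph{Trans. Amer. Math. Soc.} 212 (1975), 315--331.

\bibitem{DL} R. J. DiPerna and P.-L. Lions, Ordinary differential equations, transport theory and Sobolev spaces, \emph{Invent. Math.} 98 (1989), 511--547.

\bibitem{Fei} E. Feireisl, On compactness of solutions to the compressible isentropic Navier-Stokes equations when the density is not square integrable, \emph{Comment. Math. Univ. Carolin.} 42 (2001), 83--98.

\bibitem{FNP} E. Feireisl, A. Novotn\'y, and H. Petzeltov\'a, On the existence of globally defined weak solutions to the Navier-Stokes equations, \emph{J. Math. Fluid Mech.} 3 (2001), 358--392.

\bibitem{Lions} P.-L. Lions, \emph{Mathematical Topics in Fluid Mechanics, Vol. 2: Compressible Models}, Oxford University Press, 1998.

\bibitem{LM} P.-L. Lions and N. Masmoudi, Global solutions for some Oldroyd models of non-Newtonian flows, \emph{Chinese Ann. Math. Ser. B} 21 (2000), 131--146.

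\bibitem{Mil} G. W. Milton, \emph{The Theory of Composites}, Cambridge University Press, 2002.

\bibitem{PZ} M. Paicu and A. Zarnescu, Global existence and regularity for the full coupled Navier-Stokes and $Q$-tensor system, \emph{SIAM J. Math. Anal.} 43 (2011), 2009--2049.

\bibitem{Tar} L. Tartar, H-measures, a new approach for studying homogenisation, oscillations and concentration effects in partial differential equations, \emph{Proc. Roy. Soc. Edinburgh Sect. A} 115 (1990), 193--230.

\bibitem{VK} V. A. Vaigant and A. V. Kazhikhov, On existence of global solutions to the two-dimensional Navier-Stokes equations for a compressible viscous fluid, \emph{Siberian Math. J.} 36 (1995), 1108--1141.

\bibitem{VY} A. Vasseur and C. Yu, Existence of global weak solutions for 3D degenerate compressible Navier-Stokes equations, \emph{Invent. Math.} 206 (2016), 935--974.

\bibitem{WXY} D. Wang, X. Xu, and C. Yu, Global weak solution for a coupled compressible Navier-Stokes and $Q$-tensor system, \emph{Commun. Math. Sci.} 13 (2015), 49--82.

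\bibitem{YY} F. Yang and X. Yang, Global well-posedness and decay rates for the three dimensional incompressible active liquid crystals, arXiv:2605.04625.

\bibitem{ZSX} Y. Zhang, H. N. Soe, and Z. Xu, Leray-Hopf type weak solutions for the three-dimensional Beris-Edwards system with stable Landau-de Gennes potential, arXiv:2605.16997.

\end{thebibliography}
\end{document}
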